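# Knotting probabilities for a confined polymer

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the Frisch–Wasserman–Delbrück conjecture for a ring polymer kept in a container of fixed size. For confined equilateral, Gaussian and uniform random polygons $K_n$ with $n$ edges, we show that

$$\sup_K\mathbb P\{K_n\text{ has knot type }K\}\le\exp\{-\theta n^{2/9}\}.$$

The same bound holds for random petal and grid diagrams. The method identifies the leading parts of the Conway coefficients with the energy of a charged polymer and its higher analogues. We also show that in every spatial embedding of a large complete graph, almost all Hamiltonian cycles are knotted.

**Résumé.** Nous démontrons la conjecture de Frisch–Wasserman–Delbrück pour un polymère annulaire confiné dans un domaine fixe : chaque type de nœud a une probabilité au plus $\exp\{-\theta n^{2/9}\}$. Cette borne vaut aussi pour les diagrammes aléatoires en pétales et en grille. La méthode relie le polynôme de Conway à l'énergie d'un polymère chargé. Nous montrons aussi que, dans tout plongement d'un grand graphe complet, presque tous les cycles hamiltoniens sont noués.

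## 1. Introduction

A ring polymer is usually pictured as a closed polygon $K_n$ in $\mathbb R^3$ whose vertices $X_1,\dots,X_n$ perform a random walk. Frisch and Wasserman [15] and Delbrück [9] conjectured that a long ring is knotted with probability close to one. In free space this was proved by Sumners and Whittington [25] and Pippenger [20] on the lattice, by Diao, Pippenger and Sumners [12] for Gaussian steps, and by Diao [10] for unit steps. The last two papers bound the probability of the unknot by $\exp\{-n^\varepsilon\}$ for some $\varepsilon>0$. All of these proofs find a small knot tied in a ball that the rest of the chain does not enter.

Knotted polymers are often met in confinement, the standard example being the DNA of a bacteriophage [3]. In a fixed container the density of strands grows with $n$, and the empty balls needed for those proofs are no longer available. Simulations [2, 11] indicate that confinement favors knotting, but as far as we know the conjecture has remained open in this setting. See [13, 14] for discussion.

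Let $D\subset\mathbb R^3$ be a nonempty bounded open set and let $\sigma$ be a rotation invariant step distribution. We give $(X_1,\dots,X_n)$ the law

$$\frac1{Z_n}\prod_{i=1}^n1_D(x_i)\,\sigma(x_{i+1}-x_i)\,dx_1\cdots dx_n,\qquad x_{n+1}=x_1, \tag{1.1}$$

and assume one of the following.

**(A)** $\sigma$ is uniform on the unit sphere, and $D$ is convex and contains a closed ball of radius one.

**(B)** $\sigma$ has a density that is bounded above and away from zero on $\{|v|\le\operatorname{diam}D\}$.

Case (A) is the confined equilateral polygon. Case (B) includes the confined Gaussian polygon and Millett's uniform random polygon [19], whose vertices are independent and uniform in $D$. Write

$$\nabla(K)=\sum_{m\ge0}c_m(K)z^m$$

for the Conway polynomial of a knot $K$.

**Theorem 1.1.** *Under (A) or (B), there is $\theta>0$ such that for all large $n$,*

$$\sup_{P\in\mathbb Z[z]}\mathbb P\{\nabla(K_n)=P\}\le\exp\{-\theta n^{2/9}\}. \tag{1.2}$$

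*In particular, every knot type, including the unknot, has probability at most $\exp\{-\theta n^{2/9}\}$.*

The exponent arises as follows. To gain a factor $2^{-r}$ we use about $r^3$ suitably placed contacts between strands, and to find each of them we examine about $r^{3/2}$ edges. Thus $n\asymp r^{9/2}$. We expect the true decay to be at least exponential in $n$, but we do not prove this.

Two combinatorial models present the same difficulty. In the *petal model* [1, 14], $n$ is odd and $n$ strands pass through a single multiple crossing, with heights in uniformly random order. In the *grid model* [13], the $n$ rows and the $n$ columns of a grid diagram are visited in two independent uniformly random orders.

**Theorem 1.2.** *The bound (1.2) holds in the petal model and in the grid model.*

Our last result needs no assumption on the geometry.

**Theorem 1.3.** *There is an absolute constant $C$ such that the following holds for all large $n$. For every polygonal embedding of the complete graph on $n$ vertices in $\mathbb R^3$, a uniformly chosen Hamiltonian cycle $K_n$ satisfies*

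$$\sup_{k\in\mathbb Z}\mathbb P\{c_2(K_n)=k\}\le n^{-1/2}\exp\{C(\log\log n)^2\}. \tag{1.3}$$

The closest earlier work is that of Even-Zohar, Hass, Linial and Nowik [14]. They proved that each knot type has probability $O(n^{-1/10})$ in the petal model, by applying random swaps and a Littlewood–Offord bound to the invariant $c_2$. Witte [27] carried their method over to grid diagrams. The use of local moves and anti-concentration in this problem is due to [14]. A single coefficient $c_m$ is polynomially bounded in $n$, however, so it can only give polynomial decay. We use about $n^{2/9}$ coefficients at once. As for Theorem 1.3, Conway and Gordon [7] showed that a knotted Hamiltonian cycle exists when $n=7$. The later counts known to us, such as Hirano's [17], guarantee only a small fixed proportion of knotted cycles.

We freeze the geometry and work with independent signs, as in Chen's treatment [6] of the energy of a charged polymer. For a walk $\{S_j\}$ carrying charges $\{\omega_j\}$, he writes

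$$2\sum_{j<k}\omega_j\omega_k1_{\{S_j=S_k\}}=\sum_xs_x^2-\sum_j\omega_j^2,\qquad s_x=\sum_j\omega_j1_{\{S_j=x\}}. \tag{1.4}$$

Once the walk is frozen, the site charges $s_x$ are independent, and each is governed by the local time at $x$. The energy can therefore be studied one site at a time.

A similar structure appears inside a random knot. The charges $\omega_j$ are attached to contacts between strands, and we group the contacts into sites according to their positions along the chain. With the geometry frozen, the leading part of $c_2$ is exactly the energy $\sum_{j<k}\omega_j\omega_k1_{\{S_j=S_k\}}$. The leading parts of the higher coefficients encode the power sums

$$\sum_xs_x^4,\qquad\sum_xs_x^6,\qquad\dots.$$

If there are $r$ sites, then the first $r$ even power sums determine the site charges up to order and sign. When each site holds $q$ contacts, this suggests a probability of order $2^rr!\,q^{-r/2}$.

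The obstacle is that the Conway coefficients also have terms of lower degree. These record how the whole chain is entangled, and we have no control over their size. For this reason we use a dimension count, which does not see terms of lower degree.

Section 2 carries out this count (Proposition 2.1). In Section 3 we show how to find the required contacts and prove Theorem 1.1. Sections 4 and 5 contain the proofs of Theorems 1.2 and 1.3.

## 2. Site charges and anti-concentration

All curves are polygonal and oriented. The Conway polynomial satisfies $\nabla(L_+)-\nabla(L_-)=z\nabla(L_0)$. Its constant term is $1$ for a knot and $0$ for a link with several components.

Extend $\nabla$ to knots with transversal double points by $\nabla(L_\times)=\nabla(L_+)-\nabla(L_-)$. If there are $j$ double points, the result is $z^j$ times the Conway polynomial of the link obtained by smoothing them. Hence $c_m$ vanishes when $j>m$. When $j=m$ it equals $w(\Delta)$, where $\Delta$ is the chord diagram of the double points and

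$$w(\Delta)=\begin{cases}1,&\text{if oriented smoothing along all chords leaves one circle},\\0,&\text{otherwise}.\end{cases}$$

A *bracelet* with $N$ switches consists of a knot, disjoint subarcs $\gamma_1^0,\dots,\gamma_N^0$ numbered along it, and alternative arcs $\gamma_a^1$ with the same endpoints as $\gamma_a^0$. We require that for every $\epsilon\in\{0,1\}^N$ the closed curve $K_\epsilon$ that uses the arcs $\gamma_a^{\epsilon_a}$ is simple. The two arcs of one switch may meet or coincide. The cycles $Q_a=\gamma_a^1-\gamma_a^0$ are pairwise disjoint, and we write

$$\lambda_{ab}=\operatorname{lk}(Q_a,Q_b)$$

for their linking numbers. A pair $\{a,b\}$ of switches is regarded as a chord joining their positions on the circle.

The first lemma belongs to Goussarov's theory of interdependent modifications [16]; see also Bar-Natan [5] and, for $m=2$, Taniyama and Yasuhara [26]. We include a proof.

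**Lemma 2.1.** *The multilinear polynomial representing $\epsilon\mapsto c_m(K_\epsilon)$ has degree at most $2m$. Its homogeneous part of degree $2m$ is*

$$\sum_Mw(M)\prod_{\{a,b\}\in M}\lambda_{ab}\epsilon_a\epsilon_b, \tag{2.1}$$

*where $M$ runs over the collections of $m$ disjoint pairs of switches.*

**Proof.** The coefficient of a monomial is an alternating sum over the states of its switches, the other switches being frozen in state $0$. It is therefore enough to compute

$$\Phi=\sum_{\epsilon\in\{0,1\}^N}(-1)^{N-|\epsilon|}c_m(K_\epsilon),\qquad|\epsilon|=\sum_a\epsilon_a,$$

for bracelets with $N\ge2m$. We allow in addition $j$ double points on the frozen part of the curve, with chord diagram $\Delta$, and claim that

$$\Phi=\begin{cases}0,&N>2(m-j),\\[2pt]\displaystyle\sum_Mw(\Delta\cup M)\prod_{\{a,b\}\in M}\lambda_{ab},&N=2(m-j).\end{cases} \tag{2.2}$$

Here $M$ runs over the perfect matchings of the switches.

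We use downward induction on $j$. The claim is clear if $j>m$, and also if $j=m$ and $N=0$. Suppose then that $j\le m$ and $N\ge\max\{1,2(m-j)\}$. After a small perturbation, which changes no knot type and no linking number, the two arcs of each switch meet only at their ends.

Deform $\gamma_1^1$ into $\gamma_1^0$ by a generic homotopy with fixed endpoints, keeping everything else at rest. At the end, $\Phi=0$ and $\lambda_{1b}=0$ for all $b$. Along the way $\Phi$ can change only at finitely many crossing changes, which are of two kinds.

In the first kind, the moving arc passes through itself or through the frozen part. Only terms with $\epsilon_1=1$ are affected. Up to sign, the jump is the alternating sum for a bracelet with $j+1$ double points and $N-1$ switches. It vanishes by induction, because $N-1>2(m-j-1)$.

In the second kind, the moving arc passes through $\gamma_b^i$ for some $b\ne1$. Only terms with $\epsilon_1=1$ and $\epsilon_b=i$ are affected. If the crossing turns from negative to positive, the jump is $(-1)^{1-i}\Phi_b$. Here $\Phi_b$ is the alternating sum for a bracelet with $N-2$ switches and chord diagram $\Delta\cup\{\{1,b\}\}$. At the same instant $\lambda_{1b}$ jumps by $(-1)^{1-i}$.

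By induction, $\Phi_b=0$ if $N>2(m-j)$. If $N=2(m-j)$, then $\Phi_b$ is given by (2.2) and depends neither on $i$ nor on the instant. In both cases $\Phi-\sum_{b\ne1}\lambda_{1b}\Phi_b$ is constant during the homotopy, and so it is zero. This proves (2.2). □

The next lemma is a standard bound by a Hilbert function, in the spirit of Smolensky [23]. Put

$$R=\mathbb Q[\epsilon_1,\dots,\epsilon_N]/(\epsilon_1^2,\dots,\epsilon_N^2).$$

**Lemma 2.2.** *Let $A\subset\{0,1\}^N$. For each $i$, let $g_i$ be a homogeneous polynomial of degree $d_i\ge1$ that agrees on $A$ with a polynomial of degree less than $d_i$. If $I$ is the ideal of $R$ generated by the $g_i$, then $\#A\le\dim R/I$.*

**Proof.** Let $\mathcal B$ be a set of monomials forming a basis of $R/I$. Any monomial of degree $d$ can be written as a linear combination of elements of $\mathcal B$ plus

$$\sum_ih_ig_i+\sum_ah_a'\epsilon_a^2,$$

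where every product is homogeneous of degree $d$. Since $\epsilon_a^2=\epsilon_a$ on $A$, this expression agrees on $A$ with a polynomial of degree less than $d$. By induction on $d$, the set $\mathcal B$ spans all functions on $A$. □

We say that a bracelet has *type $(r,q)$* if it has the following structure. Its $2rq$ switches form $r$ consecutive runs of length $2q$, called *sites*. Within each site, the $i$th and the $(q+i)$th switch form a *contact*, for $1\le i\le q$. Finally, $\lambda_{ab}\ne0$ if and only if $\{a,b\}$ is a contact. Thus the chords of two contacts cross exactly when they belong to the same site.

**Proposition 2.1.** *For every bracelet of type $(r,q)$ and every polynomial $P$,*

$$2^{-2rq}\,\#\{\epsilon:\nabla(K_\epsilon)=P\}\le2^rr!\Big(\frac2{q+1}\Big)^{r/2}. \tag{2.3}$$

**Proof.** For a contact $j=\{a,b\}$, let $S_j\in\{1,\dots,r\}$ be its site. Define the following elements of $R$:

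$$\omega_j=\lambda_{ab}\epsilon_a\epsilon_b,\qquad s_x=\sum_j\omega_j1_{\{S_j=x\}}.$$

Since $\omega_j^2=0$, the element $s_x^k/k!$ is the $k$th elementary symmetric function of the charges at the site $x$.

Consider $k\ge1$ pairwise crossing chords on a circle. Smoothing them permutes the $2k$ arcs by $i\mapsto i+k+1\pmod{2k}$. This leaves $\gcd(k+1,2k)$ circles, that is, one for even $k$ and two for odd $k$. Different sites occupy disjoint intervals of the circle. Hence a set $M$ of contacts has $w(M)=1$ exactly when it contains an even number of contacts from each site.

By Lemma 2.1, the part of degree $2m$ of $c_m(K_\epsilon)$ is therefore $G_m(s_1,\dots,s_r)$, where

$$\sum_{m\ge0}G_m(s_1,\dots,s_r)z^m=\prod_{x=1}^r\cosh(zs_x). \tag{2.4}$$

In particular $G_2=\frac12\sum_xs_x^2$, which is the identity (1.4) read in $R$.

Regard $s_1,\dots,s_r$ for a moment as indeterminates, and let $J$ be the ideal of $\mathbb Q[s_1,\dots,s_r]$ generated by $G_2,G_4,\dots,G_{2r}$. All Conway coefficients are constant on the set counted in (2.3). So Lemma 2.2 gives

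$$\#\{\epsilon:\nabla(K_\epsilon)=P\}\le\dim R/JR. \tag{2.5}$$

The product formula

$$\cosh y=\prod_{i\ge1}\Big(1+\frac{4y^2}{(2i-1)^2\pi^2}\Big)$$

shows that the coefficient of $y^{2k}$ in $\log\cosh y$ is nonzero for every $k\ge1$. Taking the formal logarithm of (2.4) modulo $J$, we obtain

$$\sum_{x=1}^rs_x^{2k}\in J,\qquad k=1,\dots,r.$$

By Newton's identities, $J$ contains the elementary symmetric functions of $s_1^2,\dots,s_r^2$. The ring $\mathbb Q[u_1,\dots,u_r]$ is generated over the symmetric polynomials by the monomials $\prod_xu_x^{i_x}$ with $0\le i_x<x$ (Artin [4]). It follows that $\mathbb Q[s_1,\dots,s_r]/J$ is spanned by the $2^rr!$ monomials $\prod_xs_x^{i_x}$ with $0\le i_x<2x$.

Let $V$ be a linear complement of $\sum_xs_xR$ in $R$. Since the $s_x$ are nilpotent in $R$, we have $R=\mathbb Q[s_1,\dots,s_r]V$. Moreover $R=\bigotimes_xR_x$, where $R_x$ is generated by the variables of the site $x$. Consequently,

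$$\dim R/JR\le2^rr!\,\dim V=2^rr!\prod_{x=1}^r\dim R_x/s_xR_x. \tag{2.6}$$

This factorization plays the role of the independence of the site charges.

To estimate a single site we use the linear algebra proof of Sperner's theorem [21, 24]. A monomial of $R_x$ contains none, one or both of the variables of each contact. Fix the contacts of which it contains exactly one variable, and fix those variables. There are $\binom qi2^{q-i}$ choices that leave $i$ contacts over.

For each choice, the corresponding monomials span a subspace invariant under $s_x$. Multiplying the fixed variables by products of the remaining $\omega_j$ gives a basis of this subspace, indexed by the subsets of an $i$-element set. In this basis $s_x$ acts as the operator $U$ that sends a subset to the sum of its one-element extensions.

On subsets of size $k$ we have $U^*U-UU^*=(i-2k)\,\mathrm{Id}$. Thus $U$ is injective on level $k$ for $k<i/2$, and maps onto level $k$ for $k>i/2$. Its cokernel has dimension

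$$\binom i{\lfloor i/2\rfloor}\le\frac{2^i}{\sqrt{i+1}}.$$

By the Cauchy–Schwarz inequality,

$$\dim R_x/s_xR_x\le2^q\sum_{i=0}^q\binom qi\frac1{\sqrt{i+1}}\le4^q\Big(2^{-q}\sum_{i=0}^q\binom qi\frac1{i+1}\Big)^{1/2}\le4^q\Big(\frac2{q+1}\Big)^{1/2}.$$

Together with (2.5) and (2.6), this proves (2.3). □

## 3. Confined polygons

Proposition 2.1 imposes no condition on how the switches are entangled with the frozen part of the knot. This allows us to apply it at high density. We first give a general criterion.

**Proposition 3.1.** *Let $K_n$ be random knots, and let $0<\kappa\le1\le C_0$ be constants. Suppose that for all large integers $n$ and $h$, the knot $K_n$ can be completed to a random bracelet with $N\ge\kappa n$ switches $\xi_a=(\gamma_a^0,\gamma_a^1)$ satisfying the following conditions.*

*(i) For every $\epsilon\in\{0,1\}^N$, the knot $K_\epsilon$ has the same law as $K_n$.*

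*(ii) The switches are conditionally independent given some $\sigma$-field $\mathcal F$.*

*(iii) There is a symmetric measurable relation $\sim$ between switches such that $\lambda_{ab}\ne0$ implies $\xi_a\sim\xi_b$. Almost surely, for all $a\ne b$ and every possible value $\xi$ of a switch,*

$$\mathbb P\{\xi_a\sim\xi\mid\mathcal F\}\le\frac{C_0}h,\qquad\mathbb P\{\lambda_{ab}\ne0\mid\mathcal F\}\ge\frac\kappa h. \tag{3.1}$$

*Then (1.2) holds.*

**Proof.** We work conditionally on $\mathcal F$. For a large integer $r$, put

$$q=32r^2,\qquad h=\lceil8C_0^2rq/\kappa\rceil,\qquad\ell=\lceil\sqrt h\,\rceil.$$

Note that $1\le\ell^2/h\le4$.

We first describe one trial. Fix a family $\mathcal S$ of at most $2rq$ switches, and let $I,I'$ be disjoint sets of $\ell$ indices each. Call $(a,b)\in I\times I'$ *good* if $\lambda_{ab}\ne0$ and neither $\xi_a$ nor $\xi_b$ is related to a member of $\mathcal S$. By (3.1) and independence, a given pair is good with probability at least

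$$\frac\kappa h-2\cdot\frac{2rqC_0}h\cdot\frac{C_0}h\ge\frac\kappa{2h}.$$

A pair is good with probability at most $C_0/h$. Two distinct pairs are both good with probability at most $(C_0/h)^2$; if they share an index, we see this by conditioning on the shared switch. The number $Y$ of good pairs therefore satisfies

$$\mathbb EY\ge\frac\kappa2,\qquad\mathbb EY^2\le\frac{C_0\ell^2}h+\frac{C_0^2(2\ell^3+\ell^4)}{h^2}\le4C_0+48C_0^2.$$

Hence $\mathbb P\{Y>0\}\ge(\mathbb EY)^2/\mathbb EY^2\ge p$, where $p>0$ depends only on $\kappa$ and $C_0$.

Let $T=\lceil2q/p\rceil$. Since $2rT\ell=O(r^{9/2})$, we may take $r=\lfloor\theta_1n^{2/9}\rfloor$ with $\theta_1>0$ so small that $2rT\ell\le N$. Divide the first $2rT\ell$ indices into $r$ consecutive runs. Divide each run into consecutive groups

$$I_1,\dots,I_T,\ I_1',\dots,I_T'$$

of size $\ell$, in this order.

Treat the runs one after another. Within a run, perform the trial on $(I_t,I_t')$ for $t=1,2,\dots$, taking for $\mathcal S$ all switches selected so far. After each success select one good pair, and leave the run once it has produced $q$ pairs. Every trial uses fresh switches, so it succeeds with conditional probability at least $p$. By the Chernoff bound, the probability that some run produces fewer than $q$ pairs is at most $re^{-Tp/8}\le re^{-q/4}$.

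Suppose that every run produces $q$ pairs. Then, however the unselected switches are frozen, the selected ones form a bracelet of type $(r,q)$. By Proposition 2.1,

$$2^{-N}\#\{\epsilon:\nabla(K_\epsilon)=P\}\le(2r)^r(16r^2)^{-r/2}=2^{-r}.$$

By (i), the expectation of the left-hand side is $\mathbb P\{\nabla(K_n)=P\}$. Thus

$$\mathbb P\{\nabla(K_n)=P\}\le2^{-r}+re^{-8r^2},$$

which gives (1.2). □

Let $p_k(x,y)$ be the $k$-step transition density of the walk with step law $\sigma$, killed when it lands outside $D$.

**Lemma 3.1.** *Under (A) or (B), there are $L\ge2$ and $C<\infty$ such that $C^{-1}\le p_{L-1}\le C$ on $D\times D$.*

**Proof.** Under (B) take $L=2$. Under (A), we may assume that $B(0,1+\rho)\subset D$ for some $0<\rho<1$.

The density of the sum of two unit steps is $(8\pi|v|)^{-1}$ on $\{|v|<2\}$. Convolving once more with $\sigma$ gives $p_k\le1/(8\pi)$ for $k\ge3$. We also have $p_2(x,y)\ge1/(16\pi)$ for $x,y\in B(0,\rho)$, since the intermediate vertex then lies in $D$.

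Fix an integer $m\ge\operatorname{diam}D+3$. From any $x\in\overline D$ there is a path of $m$ unit steps that ends at $0$ and has all its later vertices in $D$. Indeed, walk radially until the closed unit ball is reached, step to the unit sphere, spend the spare steps on that sphere, and finally step to $0$.

Since $D$ is open and $\overline D$ is compact, the killed walk lies in $B(0,\rho)$ at time $m$ with probability at least some $c>0$, uniformly in $x$. By the symmetry of the kernel, $p_{2m+2}\ge c^2/(16\pi)$. Take $L=2m+3$. □

**Proof of Theorem 1.1.** We verify the conditions of Proposition 3.1. Put $N=\lfloor n/(2L)\rfloor$ and $X_0=X_n$, and let $\mathcal F$ be generated by the vertices $X_{2La}$, $0\le a\le N$. Given $\mathcal F$, the triples

$$T_a=(X_{(2a-1)L-1},\,X_{(2a-1)L},\,X_{(2a-1)L+1}),\qquad1\le a\le N,$$

are independent.

Let $\nu$ be the image of $dx\,\sigma(dv)\,\sigma(dv')$ under the map $(x,v,v')\mapsto(x+v,x,x+v')$, restricted to $D^3$. By Lemma 3.1, the conditional law of each $T_a$ has a density with respect to $\nu$ that is bounded above and away from zero, uniformly in $n$ and in the conditioning.

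*The switches.* We use crankshaft moves. For a triple $(x_-,x,x_+)$, measure the angle of $x$ about the axis through $x_-$ and $x_+$. The origin of angles is chosen as a measurable function of $x_+-x_-$. Divide the circle of angles into $2h$ equal intervals, and group them into adjacent pairs.

Let $\tilde x$ be obtained by rotating $x$ through $\pm\pi/h$ into the partner interval. If the resulting point is not in $D$, put $\tilde x=x$ instead. The two arcs of the switch are $x_-xx_+$ and $x_-\tilde xx_+$.

The map $x\mapsto\tilde x$ is an involution that preserves both edge lengths. It therefore preserves the conditional law of $x$ given all other vertices. The involutions at different triples commute, so (i) holds. In particular, all the curves $K_\epsilon$ are almost surely simple. Condition (ii) holds because $\xi_a$ is a function of $T_a$.

*The upper bound in (3.1).* Put $\delta=2\pi\operatorname{diam}(D)/h$. Write $\xi\sim\xi'$ if the arcs $\gamma^0$ of the two switches come within distance $\delta$ of each other. The cycle $Q$ of a switch bounds the union of the triangles $x_-x\tilde x$ and $x_+x\tilde x$, which lies within distance $\delta/2$ of $\gamma^0$. Hence unrelated switches have linking number zero.

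Fix a line $\Gamma$ and a nonzero vector $v$. The points $x$ for which $x+\mathbb Rv$ passes within distance $\delta$ of $\Gamma$ lie in a slab of width $2\delta$. That slab meets $D$ in volume $O(\delta)$. Apply this to the two edges of $T_a$ and the two edges of a fixed $\xi$, and integrate against $\nu$. This gives the upper bound.

*The lower bound in (3.1).* In the horizontal plane consider the triples

$$T^*=\Big(\big(-\tfrac12,0\big),\big(\tfrac12,0\big),\big(0,-\tfrac{\sqrt3}2\big)\Big),\qquad T^{**}=\Big(\big(0,-\tfrac12\big),\big(0,\tfrac12\big),\big(-\tfrac{\sqrt3}2,0\big)\Big).$$

They have unit edges and lie in the unit ball. The two paths meet only where their first edges cross, transversally and at their midpoints. After a translation, and in case (B) a contraction, both triples lie in $D^3$ and in the support of $\nu$.

For $(T,T')$ near $(T^*,T^{**})$, the horizontal projections of the first edges cross at a single point. Let $\Psi(T,T')$ be the height of the edge of $T'$ minus the height of the edge of $T$ over that point. This is a smooth function.

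At $(T^*,T^{**})$, rotating either middle vertex about its axis moves it vertically with nonzero speed. So in a fixed neighborhood of $(T^*,T^{**})$, the derivatives of $\Psi$ along the two rotations have constant signs and modulus at least some $c>0$.

Let $h$ be large and let $(T,T')$ lie in a smaller fixed neighborhood. The projections of the corresponding cycles $Q,Q'$ then cross at exactly four points. The height differences at these points are the values of $\Psi$ at the four combinations of states. By the derivative bounds, the smallest of these values is at least $c\pi/h$ below the other three.

Translating $T'$ vertically by $t$ commutes with the switch and adds $t$ to all four values. For $t$ in an interval of length $c\pi/h$, exactly one of them is negative. Then $Q'$ passes under $Q$ exactly once, and $\operatorname{lk}(Q,Q')=\pm1$.

Fix $t_0>0$ so small that vertical translates by $|t|\le t_0$ of triples near $T^{**}$ remain inside $D$ and inside the above neighborhood. Restrict $T$, the edge vectors of $T'$ and the horizontal position of $T'$ to small fixed neighborhoods of their reference values. If these neighborhoods are small enough and $h$ is large, the interval just found lies in $[-t_0,t_0]$. Under $\nu$ the vertical position is distributed according to Lebesgue measure. Fubini's theorem therefore gives

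$$(\nu\otimes\nu)\{\operatorname{lk}(Q,Q')\ne0\}\ge c'/h$$

for some $c'>0$. This proves the lower bound, and Proposition 3.1 applies. □

## 4. Petal and grid diagrams

In both models a uniformly random order can be produced by independent uniform variables on $(0,1)$. Divide $(0,1)$ into $h$ equal cells. Let $y\mapsto\tilde y=y\pm1/(2h)$ be the involution that exchanges the two halves of each cell. It preserves Lebesgue measure.

If $y$ and $y'$ lie in the same cell, then almost surely exactly one of $y',\tilde y'$ lies between $y$ and $\tilde y$. If they lie in different cells, the two intervals are disjoint.

**Proof of Theorem 1.2.** *Petal diagrams.* Let $u_a$ be the horizontal unit vector with angle $a\pi(n+1)/n$, and let $e$ be the vertical unit vector. The random petal knot is the closed polygon

$$-u_1,\ y_1e,\ u_1,\ -u_2,\ y_2e,\ u_2,\ \dots,\ -u_n,\ y_ne,\ u_n,$$

where $y_1,\dots,y_n$ are independent and uniform. The $a$th switch replaces $y_a$ by $\tilde y_a$. Conditions (i) and (ii) of Proposition 3.1 hold with trivial $\mathcal F$. Call two switches related if their heights lie in the same cell, which has probability $1/h$.

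The cycle $Q_a$ bounds a region in a vertical plane, and this region meets the vertical axis in the interval between $y_a$ and $\tilde y_a$. For $b\ne a$, the cycle $Q_b$ crosses that plane only on the axis, at the heights $y_b$ and $\tilde y_b$. Hence $\lambda_{ab}=\pm1$ for related switches, and $\lambda_{ab}=0$ otherwise. This proves (iii).

*Grid diagrams.* Grid diagrams are the same as arc presentations [8]. Accordingly, the random grid knot is the closed polygon $A_1B_1A_2B_2\cdots A_nB_n$, where

$$A_a=(y_a,0,0),\qquad B_a=(0,z_a,1),$$

and all the $y_a,z_a$ are independent and uniform. The first coordinate axis is the binding, and each $B_a$ determines a page.

For even $a$, place a switch on the arc $B_{a-1}A_aB_a$ by replacing $y_a$ with $\tilde y_a$. These switches are independent and satisfy (i). Again call two switches related if their $y$-coordinates lie in the same cell.

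The cycle $Q_a$ bounds two triangles, which lie in the pages of $B_{a-1}$ and $B_a$. Their common base is the interval between $y_a$ and $\tilde y_a$ on the binding. Another cycle $Q_b$ can meet this disk only on the binding. It misses the disk if the two switches are unrelated, and meets it at exactly one point if they are related.

At that point it crosses the disk exactly when the pairs $\{z_{a-1},z_a\}$ and $\{z_{b-1},z_b\}$ interlace. This has probability $1/3$, independently of the $y$-coordinates. Thus $\mathbb P\{\lambda_{ab}\ne0\}=1/(3h)$, and (iii) holds. □

## 5. Hamiltonian cycles in spatial graphs

In an arbitrary embedding we cannot make the unwanted linking numbers vanish, so we use only the coefficient $c_2$. We need two published results.

The first is the theorem of Conway and Gordon [7] and Sachs [22]: every spatial embedding of the complete graph on six vertices contains two disjoint triangles with odd linking number.

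The second is due to Meka, Nguyen and Vu [18]. Let $F$ be a multilinear polynomial of degree four in independent uniform signs. Suppose that $F$ contains $r\ge3$ monomials of degree four, on pairwise disjoint sets of variables, whose coefficients have modulus at least one. Then, for an absolute constant $B$,

$$\sup_t\mathbb P\{F=t\}\le B\,r^{-1/2}\exp\{B(\log\log r)^2\}. \tag{5.1}$$

For four distinct vertices $u,v,w,z$ of the graph, let $Q(u,v,w,z)$ be the cycle given by the path $uwvz$ minus the path $uvwz$.

**Lemma 5.1.** *Any eight vertices of the embedded graph can be ordered as $v_1,\dots,v_8$ so that*

$$\operatorname{lk}\big(Q(v_1,v_2,v_3,v_4),Q(v_5,v_6,v_7,v_8)\big)\ne0.$$

**Proof.** Write $[vwz]$ for an oriented triangle. As cycles, $-Q(u,v,w,z)=[uvw]+[vwz]$. Consequently,

$$Q(u,v,w,z)+Q(u,w,z,v)+Q(u,z,v,w)=-4[vwz].$$

Among the eight vertices choose two disjoint triangles with nonzero linking number, and add one of the two remaining vertices to each. The identity above and the bilinearity of the linking number give the claim. □

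**Proof of Theorem 1.3.** Let $v_1,\dots,v_n$ be a uniformly random ordering of the vertices, and put $k=\lfloor n/16\rfloor$. For $1\le a\le4k$, place a switch on the path $v_{4a-3}v_{4a-2}v_{4a-1}v_{4a}$ that transposes its two middle vertices. Every $K_\epsilon$ is a uniformly distributed Hamiltonian cycle. We may therefore choose $\epsilon$ uniformly and independently of the ordering.

Of the three chord diagrams on four points, only the crossing one has $w=1$. By Lemma 2.1, $16c_2(K_\epsilon)$ is a multilinear polynomial of degree at most four in the signs $2\epsilon_a-1$. The product of the signs with indices $4i-3,\dots,4i$ has the integer coefficient

$$\lambda_{4i-3,4i-1}\,\lambda_{4i-2,4i},\qquad1\le i\le k. \tag{5.2}$$

The $2k$ linking numbers in (5.2) involve disjoint sets of eight vertices. Given these sets, their internal orderings are independent and uniform. By Lemma 5.1, each linking number is then nonzero with probability at least $1/8!$.

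The number of nonzero coefficients in (5.2) thus dominates a binomial variable with parameters $k$ and $(8!)^{-2}$. Except with probability $e^{-cn}$, it is at least $cn$, for an absolute constant $c>0$. Applying (5.1) conditionally on the ordering proves (1.3). □
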